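\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\def\om{\omega}
\def\bZ{{\mathbb Z}}
\def\bR{{\mathbb R}}
\def\bC{{\mathbb C}}
\def\Sg{\Sigma_g}
\def\Mg{{\mathcal M}_g}
\def\cP{{\mathcal P}}
\def\dbar{\bar\partial}
\newcommand\Symp{\operatorname{Symp}}
\newcommand\Ham{\operatorname{Ham}}
\newcommand\Sa{\operatorname{Symp}^{\mathrm{an}}}
\newcommand\Ha{\operatorname{Ham}^{\mathrm{an}}}
\newcommand\sign{\operatorname{sign}}
\newcommand\supp{\operatorname{supp}}
\newcommand\id{\operatorname{Id}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}

\begin{document}

\title[Real-analytic foliated surface bundles]
{Signatures of real-analytic foliated surface bundles}
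\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kotschick and Morita constructed foliated $\Sigma_g$-bundles over surfaces
with smooth area-preserving holonomy and non-zero signature. We show that the
holonomy can be made {\it real-analytic}, and we determine the possible genera
and signatures up to a universal constant: for $g\geq 3$ and $h\geq 2$, the
signature $4k$ occurs over $\Sigma_h$ whenever $(g-1)(h-1)\geq C|k|$. We also
prove that the group of real-analytic Hamiltonian diffeomorphisms of
$\Sigma_g$ is perfect for all $g\geq 2$.
\end{abstract}

\maketitle

\section{Statement of the main results}\label{s:intro}

Let $\Sg$ be the closed oriented surface of genus $g$, let $\Mg$ be its mapping
class group, and let $\om$ be an area form. Kotschick and Morita~\cite{KM}
proved that for every $g\geq 3$ there is a $\Sg$-bundle of non-zero signature,
over a closed surface of unspecified genus, whose monodromy lifts from $\Mg$ to
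the group $\Symp\Sg$ of smooth symplectomorphisms. Such a bundle carries a
foliation transverse to the fibers, with area-preserving holonomy. In this
paper we obtain real-analytic foliations of this kind, and we control the base
genus and the signature.

We take $\Sg$ and $\om$ to be real-analytic. By Moser's argument this is no
restriction, and the choice of $\om$ is immaterial. Let $\Sa\Sg$ and $\Ha\Sg$
be the groups of real-analytic elements in $\Symp\Sg$ and in the Hamiltonian
group $\Ham\Sg$. We call a bundle {\it analytically flat} if its monodromy lifts
to $\Sa\Sg$.

\begin{theorem}\label{th:main}
There is a constant $C$ with the following property. For all integers
$g\geq 3$, $h\geq 2$ and $k$ with
$$
C\,|k|\leq (g-1)(h-1)
$$
there is an analytically flat $\Sg$-bundle $E\to\Sigma_h$ with $\sign E=4k$.
\end{theorem}

Thus each signature $4k$ occurs for every fiber genus $g\geq 3$, and it occurs
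over the base of genus $2$ for all large $g$. Only the value of $C$ can be
improved. Indeed, the signature of any surface bundle over a surface is a
multiple $4k$ of four, and vanishes if $g\leq 2$ or $h\leq 1$,
see~\cite{Meyer,EKKOS}. In the remaining cases it satisfies
$2|k|\leq (g-1)(h-1)$ by~\cite{K}.

The stabilization theorem of~\cite{KM} also holds in the analytic category.

\begin{theorem}\label{th:stab}
For $g\geq 2$, every oriented $\Sg$-bundle over a closed oriented surface
becomes analytically flat after a fiber sum with a product bundle.
\end{theorem}

The fiber sum cannot be omitted, see Proposition~\ref{prop:torus}.
Theorem~\ref{th:stab} rests on the following result.

\begin{theorem}\label{th:perfect}
For all $g\geq 2$ the group $\Ha\Sg$ is perfect.
\end{theorem}

The smooth version of Theorem~\ref{th:perfect} is due to Thurston and
Banyaga~\cite{Banyaga}. Its proof uses diffeomorphisms with small supports, as
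do~\cite{KM} and the later work on foliated surface bundles
in~\cite{KM2,Bowden,Nariman}. The identity component of the group of all
analytic diffeomorphisms is simple for tori, by Herman~\cite{Herman}, and
perfect for many manifolds with circle actions, by Tsuboi~\cite{Tsuboi1}.
These results do not apply to $\Sg$ for $g\geq 2$. To our knowledge, no foliated
surface bundle of non-zero signature with analytic holonomy was known before,
even without an invariant area form.

For bundles without foliations, Baykur and Korkmaz~\cite{BK} realized the
signature $4$ for all but $19$ pairs $g\geq 3$, $h\geq 2$. They reduce the base
genus to $2$ by a displacement argument of Tsuboi~\cite{Tsuboi2} and
Burago--Ivanov--Polterovich~\cite{BIP}. We use a variant of this argument.
Together with~\cite{KM} it gives the smooth case of Theorem~\ref{th:main}, so
the main task is to pass from smooth to analytic holonomy without raising the
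base genus.

We do this by approximating the smooth holonomy by maps which are holomorphic
on a complex tube of radius $r$. The surface group relation then fails by an
error smaller than every power of $r$, and Proposition~\ref{prop:key} removes
this error. The idea is that conjugation can {\it enlarge} the domain on which
a map is holomorphic, provided its singularities lie in a suitable set of
directions. To separate the directions we use a Hamiltonian version of
Forstneri\v c's splitting lemma~\cite{For}, in the manner of Grauert's bump
method. The gain in regularity leads to a fixed point problem, in the spirit of
Mather's proof of perfectness~\cite{Mather}.

Our constant $C$ is not explicit. We also do not decide the question, raised
in~\cite{KM}, whether {\it every} surface bundle over a surface admits a smooth
foliation transverse to the fibers; see Section~\ref{s:final}.

\section{Approximation by analytic maps}\label{s:approx}

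Let $X$ be a closed real-analytic surface, possibly disconnected, whose
components have genus at least $2$. Let $\om$ be an analytic area form, and let
$t\in\Sa X$ have finite order $\nu$. Take an analytic embedding $\iota$ of $X$
in a Euclidean space. Replacing it by $(\iota,\iota t,\dots,\iota t^{\nu-1})$,
we may assume that $X\subset\bR^N$ and that $t$ is the restriction of an
orthogonal map. We give $X$ the induced metric.

Let $M\subset\bC^N$ be a thin complexification of $X$, invariant under $t$ and
under complex conjugation, on which $\om$ is holomorphic and nowhere zero. For
small $\rho$ the tube
$$
T_\rho=\{z\in M : |\Im z|<\rho\}
$$
is relatively compact in $M$. From now on $r>0$ is a small parameter, all
statements are meant for sufficiently small $r$, and constants do not depend on
$r$. We write $O(r^\infty)$ for a quantity that is $O(r^j)$ for every $j$.

Consider a family $F_r$ of real-analytic functions, tensor fields or self-maps
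of $X$. We call it {\it bounded} if, for all $\Lambda$ and $j$, it extends
holomorphically to $T_{\Lambda r}$ with $C^j$-norm $O(1)$ there. A bounded
family is {\it negligible} if it is $O(r^\infty)$ on each $T_{\Lambda r}$. It
{\it approximates} a smooth object $F$ if $F_r-F=O(r^\infty)$ on $X$. For
time-dependent objects we require uniformity in time. We use two elementary
facts.

\begin{itemize}
\item[(F1)] If a bounded family is $O(r^\infty)$ on an open set $U\subset X$,
then it is $O(r^\infty)$ on the part of $T_{\Lambda r}$ over any compact subset
of $U$. Indeed, all its derivatives are $O(r^\infty)$ at real points by
interpolation, and Taylor's formula applies.
\item[(F2)] A bounded family of self-maps sends $T_{\Lambda r}$ into
$T_{C\Lambda r}$, since it is uniformly Lipschitz and preserves $X$.
Compositions of such families are bounded. By Gronwall's lemma, so are the
flows of bounded vector fields for times in $[-1,1]$.
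\end{itemize}

\begin{lemma}\label{lem:approx}
{\rm (i)} Smooth functions and vector fields have approximating families.

{\rm (ii)} For $b\in\Symp X$ there are analytic $b_r\in b\cdot\Ham X$ such that
$b_r^{\pm1}$ approximates $b^{\pm1}$.

{\rm (iii)} If $\xi_r\in\Ha X$ approximates the identity, then $\xi_r$ is the
time-one map of a negligible time-dependent Hamiltonian.
\end{lemma}
\begin{proof}
(i) Extend the function with compact support to $\bR^N$, and multiply its
Fourier transform by $\chi(r\,\cdot)$, where $\chi$ is an even cut-off function
equal to $1$ near $0$. For vector fields do this componentwise and project to
$TX$.

(ii) Choose an analytic diffeomorphism close to $b$ and make it symplectic by
Moser's argument. This preserves analyticity if one uses the primitive given by
Hodge theory. Then correct the flux by the symplectic flow of a harmonic
$1$-form. We obtain an analytic $b'$ with $b=b'\phi_H$, where $\phi_H$ is the
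time-one map of a smooth Hamiltonian $H$. Put $b_r=b'\phi_{H_r}$ with $H_r$ as
in (i).

(iii) The usual construction of a Weinstein chart around the diagonal of
$X\times X$ uses an exponential map, the radial homotopy operator and a Moser
flow. It can therefore be done analytically. In this chart the graph of $\xi_r$
becomes the graph of a closed $1$-form $\sigma_r$. By (F1), $\xi_r-\id$ is
negligible. A map that differs negligibly from the identity has an inverse of
the same kind, by the contraction principle on the tubes. Hence $\sigma_r$ is
negligible.

The flux groups of the components of $X$ vanish, so $\sigma_r$ is exact, and
the graphs of $s\sigma_r$, $s\in[0,1]$, define a Hamiltonian isotopy from $\id$
to $\xi_r$, see~\cite[Chapter 10]{MS}. Its vector field is negligible by the
same inversion argument. Integrating along paths in the tubes gives a
negligible Hamiltonian.
\end{proof}

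For a function $F$ and a diffeomorphism $c$ we write $c_*F=F\circ c^{-1}$. Call
a smooth function $f$ on $X$ {\it ample} if every point has a Darboux chart
$(x_1,x_2)$ such that each of
\begin{equation}\label{eq:ten}
\pm x_1,\quad \pm x_2,\quad \pm x_1^2,\quad \pm x_2^2,\quad \pm x_1x_2
\end{equation}
agrees near that point with one of the translates $t^j_*f$. The next statement
is the technical core of the paper. It is proved in Section~\ref{s:key}.

\begin{proposition}\label{prop:key}
Let $b\in\Symp X$ be supported in a compact set $Q$ with $tQ\cap Q=\emptyset$.
Let $f$ and $f'$ be ample functions such that $Q$, $\supp f$ and $\supp f'$ are
pairwise disjoint. Then there are analytic $a_r\in b\cdot\Ham X$ with the
following properties.

{\rm (i)} The families $a_r^{\pm1}$ are bounded. On $X$ they differ by
$O(r^\infty)$ from $(bc_r)^{\pm1}$, where $c_r$ is a diffeomorphism supported
in $\supp f\cup\supp f'$.

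{\rm (ii)} If $\xi_r\in\Ha X$ approximates the identity, then for small $r$
there are $u,v\in\Ha X$ with
\begin{equation}\label{eq:key}
v\,ut\,v^{-1}=a_rua_r^{-1}\,\xi_r\,t \ .
\end{equation}
\end{proposition}

\section{Proofs of Theorems~\ref{th:main}, \ref{th:stab}
and~\ref{th:perfect}}\label{s:proofs}

In this section we assume Proposition~\ref{prop:key}. By a {\it system} on a
closed surface we mean a finite set of smooth functions which, near each point,
contains the ten functions~\eqref{eq:ten} of some Darboux chart. Cutting off in
a finite atlas gives systems whose members are supported in arbitrarily small
disks.

\subsection{Proof of Theorem~\ref{th:perfect}}
Choose a system of $m$ functions on $\Sg$. Let $X=\Sg\times\bZ/2m$, and let $t$
be the cyclic shift. Placing the $m$ functions on the first $m$ components, and
again on the last $m$, we obtain ample functions $f$ and $f'$ with disjoint
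supports. Apply Proposition~\ref{prop:key} with $b=\id$ and $Q=\emptyset$, so
that $a_r\in\Ha X$.

Let $\varphi\in\Ha\Sg$. By~\cite{Banyaga} it is a product of commutators of
smooth Hamiltonian diffeomorphisms. Approximating these by
Lemma~\ref{lem:approx}, we get a product $\varphi_r$ of commutators in $\Ha\Sg$
which approximates $\varphi$. Let $\xi_r$ be $\varphi\varphi_r^{-1}$ on one
component of $X$ and the identity on the others.

Adding the classes of the components defines a homomorphism from
$\Ha X=(\Ha\Sg)^{2m}$ to the abelianization of $\Ha\Sg$. It is invariant under
conjugation by $t$. Equation~\eqref{eq:key} reads
$vu(tv^{-1}t^{-1})=a_rua_r^{-1}\xi_r$, so this homomorphism vanishes on
$\xi_r$. Hence $\varphi$ is a product of commutators. \qed

\subsection{Proof of Theorem~\ref{th:stab}}
By~\cite[Theorem 2]{KM}, the flux homomorphism extends to a crossed homomorphism
$\Symp\Sg\to H^1(\Sg;\bR)$. Its zero set is a subgroup which maps onto $\Mg$
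with kernel $\Ham\Sg$. By Lemma~\ref{lem:approx}(ii), every mapping class has
an analytic lift in this subgroup.

Choose such lifts for the monodromies of standard generators of the fundamental
group of the base. The product of their commutators lies in $\Ha\Sg$. By
Theorem~\ref{th:perfect}, its inverse is a product of $n$ commutators in
$\Ha\Sg$ for some $n$. The resulting relation lifts the monodromy of the fiber
sum with $\Sg\times\Sigma_n$. \qed

\subsection{Bundles over the surface of genus two}
With $[x,y]=xyx^{-1}y^{-1}$, consider the word
\begin{align*}
R(t,a,V,W)&=aWa^{-1}V^{-1}W^{-1}tVt^{-1}\\
&=[a,W]\,[WV^{-1}W^{-1},tW^{-1}] \ .
\end{align*}
A solution of $R=1$ in a group thus defines a representation of
$\pi_1\Sigma_2$. Suppose that $R(t,a,V,W)=\xi$ and that
$vutv^{-1}=aua^{-1}\xi t$. Then
\begin{equation}\label{eq:correct}
R(ut,\,v^{-1}a,\,Vv,\,uW)=v^{-1}(aua^{-1}\xi t)\,v\,t^{-1}u^{-1}=1 \ .
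\end{equation}

\begin{proposition}\label{prop:two}
There is a constant $C_1$ such that, for $g\geq 3$ and $C_1|k|\leq g-1$, there
is an analytically flat $\Sg$-bundle over $\Sigma_2$ of signature $4k$.
\end{proposition}
\begin{proof}
We may assume $k\neq 0$. Let $F$ be a compact surface of genus $3$ with one
boundary component. There is a $\Sigma_3$-bundle over a surface with signature
$4$ and a section of square zero, see~\cite[Theorem 1 and the proof of
Theorem 2]{EKKOS}. Its monodromy lifts to the mapping class group of $F$. The
construction of~\cite[Section 5]{KM} turns it into a bundle of the same
signature, over a surface of some genus $n_0$, whose holonomy consists of
symplectomorphisms supported in the interior of $F$.

Take $|k|$ copies of the resulting relation, or of its inverse, and insert
trivial commutators. We obtain such symplectomorphisms $\alpha_i,\beta_i$ for
$1\leq i\leq n=2n_0|k|$, equal to the identity for odd $i$, such that
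$$
[\alpha_1,\beta_1]\cdots[\alpha_n,\beta_n]=1 \ ,
$$
and such that the associated bundle has signature $4k$.

Put $\Pi_0=V_0=1$ and $\Pi_i=\beta_i\cdots\beta_1$, and define
\begin{gather*}
b_i=\Pi_{i-1}^{-1}\alpha_i\Pi_{i-1} \ ,\qquad
W_i=\Pi_{i-1}^{-1}\beta_i\Pi_{i-1} \ ,\\
V_i=W_i^{-1}V_{i-1}\,b_iW_ib_i^{-1} \ .
\end{gather*}
Since $\Pi_i=\Pi_{i-1}W_i$, induction gives
\begin{equation}\label{eq:V}
\Pi_iV_i\Pi_i^{-1}=[\alpha_1,\beta_1]\cdots[\alpha_i,\beta_i] \ .
\end{equation}

Let $X=\Sg\to\Sigma_2$ be the cyclic covering of degree $g-1$ dual to a
non-separating simple closed curve, with the pulled-back area form. Let $\tau$
be the corresponding generator of the deck group. Then $X$ is a cyclic chain of
two-holed tori $P_i=\tau^iP_0$. Put $t=\tau^3$, and embed $F$ in the interior
of $P_0\cup P_1\cup P_2$, scaling its area form as needed.

Fix a system on $\Sigma_2$, independent of $g$ and $k$, whose members are
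supported in disks so small that each lift lies in the interior of the union of
two consecutive $P_i$. Lift each member three times, to positions representing
the three residue classes modulo $3$, and choose all these lifts in pairwise
disjoint disks. Their sum $f$ is ample for $t$. Construct $f'$ in the same way,
disjointly from $f$. Both fit into a number $C_0$ of consecutive $P_i$ that is
independent of $g$ and $k$. For a suitable $C_1$ our hypothesis implies
$$
g-1\geq 3(n+2)+C_0 \ .
$$
We can therefore arrange that $F,tF,\dots,t^{n+1}F$, $\supp f$ and $\supp f'$
are pairwise disjoint.

Define elements of $\Symp X$ by
$$
b=\prod_{i=1}^n t^ib_it^{-i} \ ,\qquad
V=\prod_{i=1}^n t^iV_it^{-i} \ ,\qquad
W=\prod_{i=1}^n t^iW_it^{-i} \ .
$$
For $1\leq i\leq n$, the component of $R(t,b,V,W)$ on $t^iF$ is
$b_iW_ib_i^{-1}V_i^{-1}W_i^{-1}V_{i-1}=1$. Hence
\begin{equation}\label{eq:R}
R(t,b,V,W)=t^{n+1}V_nt^{-n-1} \ ,
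\end{equation}
which is the identity by~\eqref{eq:V}.

The support of $b$ lies in the union $Q$ of the $t^iF$ with $i\leq n$ even, and
$tQ\cap Q=\emptyset$. Let $a_r$ be given by Proposition~\ref{prop:key}, and let
$V_r$ and $W_r$ approximate $V$ and $W$ as in Lemma~\ref{lem:approx}(ii). Put
$\xi_r=R(t,a_r,V_r,W_r)$. This is Hamiltonian, because $\Ham X$ is a normal
subgroup. As $c_r$ commutes with $W$, we have $R(t,bc_r,V,W)=1$, and so $\xi_r$
approximates the identity. Now~\eqref{eq:key} and~\eqref{eq:correct} give a
solution of $R=1$ in $\Sa\Sg$ with the same mapping classes as $t,b,V,W$.

It remains to compute the signature. Meyer's cocycle~\cite{Meyer} defines a
central extension of $\Mg$ by $\bZ$. The signature of a bundle is the value of
the surface relator on arbitrary lifts of the monodromies to this extension.
The mapping class groups of the disjoint subsurfaces $t^iF$ commute in $\Mg$.
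Their preimages in the extension also commute, because the commutator pairing
is a bihomomorphism to $\bZ$ and the mapping class group of $F$ is
perfect~\cite{Korkmaz}.

Therefore we may choose lifts of $t$, $\alpha_i$ and $\beta_i$, and repeat the
derivation of~\eqref{eq:V} and~\eqref{eq:R} in the extension. It shows that our
bundle has the same signature as the $\Sg$-bundle over $\Sigma_n$ defined by
the $\alpha_i$ and $\beta_i$. By Novikov additivity this is $4k$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
Fiber sums of analytically flat bundles are analytically flat, and both the
base genera and the signatures add.

Suppose that $g-1\geq C_1$. Summing $\lfloor h/2\rfloor$ bundles from
Proposition~\ref{prop:two}, and a product bundle if $h$ is odd, realizes all
$k$ with $|k|\leq\lfloor (g-1)/C_1\rfloor\lfloor h/2\rfloor$. This includes all
$k$ with $4C_1|k|\leq(g-1)(h-1)$.

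For each of the finitely many remaining $g\geq 3$ there is a $\Sg$-bundle of
signature $4$, see~\cite[Theorem 1]{EKKOS}. By Theorem~\ref{th:stab} there is
an analytically flat one, over a surface of some genus $h_g$. Fiber sums and
reversal of the orientation of the base realize all $k$ with $h_g|k|\leq h$.
So it suffices to take $C$ larger than $4C_1$ and than all the numbers
$C_1h_g$. \qed

\section{Splitting holomorphic Hamiltonians}\label{s:split}

We return to the setting of Section~\ref{s:approx}, and prepare the proof of
Proposition~\ref{prop:key}.

\subsection{Domains}
For $z\in M$ near $X$, let $x\in X$ be the point closest to $\Re z$. Let
$\kappa_r(z)$ be the orthogonal projection of $\Im z/r$ to $T_xX$. On
$T_{\Lambda r}$ we have
\begin{equation}\label{eq:kappa}
z=x+ir\kappa_r(z)+O(r^2) \ .
\end{equation}
For a bounded, locally Lipschitz function $\psi\geq-\frac12$ on $TX$ which is
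even on each fiber, put
$$
D(\psi)=\{z\in M : |\Im z|^2/r^2<1+\psi(\kappa_r(z))\} \ .
$$
Thus $D(0)=T_r$. These domains contain $X$, are invariant under conjugation,
and satisfy $tD(\psi)=D(t_*\psi)$. They have the following further properties.

\begin{itemize}
\item[(D1)] The distance from $D(\psi-\delta)$ to $M\setminus D(\psi)$ is at
least $c\delta r$, since the defining function has gradient $O(1/r)$. So the
supremum of a holomorphic function on $D(\psi-\delta)$ is at most
$C(\delta r)^{-2}$ times its $L^2$-norm on $D(\psi)$.
\item[(D2)] If $\psi$ is smooth and its Hessian along the fibers is at most the
identity, then $D(\psi)$ is Stein. Indeed, the Levi form of the defining
function in $\bC^N$ is at least $\frac14r^{-2}-O(r^{-1})$.
\item[(D3)] If a bounded family of maps $a_r$ converges to $a$ in $C^1$ on $X$,
then $\kappa_r\circ a_r=Ta\circ\kappa_r+o(1)$ on $T_{\Lambda r}$. This follows
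from~\eqref{eq:kappa} and Taylor's formula.
\end{itemize}

We use the $L^2$-estimate of H\"ormander and Demailly~\cite{Hor,Dem} in the
following form. Let $D$ be a Stein domain in a fixed tube, $\varrho$ a smooth
plurisubharmonic function, and $\alpha$ a $\dbar$-closed $(0,1)$-form on $D$.
Then the solution of $\dbar\sigma=\alpha$ of least weighted norm satisfies
\begin{equation}\label{eq:hor}
\int_D|\sigma|^2e^{-\varrho}\leq C\int_D|\alpha|^2e^{-\varrho} \ ,
\end{equation}
with $C$ independent of $D$ and $\varrho$. This is the estimate for
$(2,1)$-forms, applied to $\alpha\wedge\om$ with the weight $\varrho+|z|^2$.
The solution is linear in $\alpha$. By uniqueness, it commutes with conjugation
when $D$ and $\varrho$ are invariant.

\subsection{Hamiltonians}
Let $\cP(\psi)$ be the Banach space of continuous paths $(H_s)_{s\in[0,1]}$ of
bounded holomorphic functions on $D(\psi)$, with the supremum norm. Call $H$
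{\it real} if $H_s(\bar z)=\overline{H_s(z)}$. Let $X_H$ be the vector field
with $i_{X_H}\om=dH$, and let $\phi^s_H$ be its flow. For real $H$ the time-one
map $\phi_H$ lies in $\Ha X$. The usual formulas
$$
(H\cdot G)_s=H_s+G_s\circ(\phi_H^s)^{-1} \ ,\qquad
(H^{-1})_s=-H_s\circ\phi^s_H
$$
give $\phi_{H\cdot G}=\phi_H\phi_G$ and $\phi_{H^{-1}}=\phi_H^{-1}$. Moreover
$\phi_{c_*H}=c\,\phi_Hc^{-1}$ for $c\in\Sa X$.

Suppose that $H,G\in\cP(\psi)$ have norms at most $c(\delta r)^2$, with $c$
small. By (D1) and Cauchy's estimates, $H\cdot G$ and $H^{-1}$ are defined in
$\cP(\psi-\delta)$, depend holomorphically on $H$ and $G$, and satisfy
\begin{equation}\label{eq:prod}
\begin{split}
\|H\cdot G-H-G\|&\leq C(\delta r)^{-2}\|H\|\,\|G\| \ ,\\
\|H^{-1}+H\|&\leq C(\delta r)^{-2}\|H\|^2 \ .
\end{split}
\end{equation}

A family of maps between such Banach spaces, or their products, is {\it tame}
if there is a $p$ such that the maps are holomorphic and bounded by $1$ on the
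ball of radius $r^p$, send $0$ to $0$, and preserve real elements. The
differential of a tame map at $0$ has norm at most $r^{-p}$. By the Schwarz
lemma, compositions of tame maps are tame. The product and the inverse are tame
as maps to $\cP(\psi-\delta)$.

\begin{lemma}\label{lem:split}
Let $\psi\geq-\frac14$ and $\beta',\beta''\geq 0$ be smooth, bounded, even
functions on $TX$. Assume that $\beta'$ and $\beta''$ have disjoint supports,
and that the Hessian of $\psi+\beta'+\beta''$ along the fibers is at most the
identity. For every small $\delta>0$ there is a tame map
$$
\cP(\psi)\longrightarrow\cP(\psi+\beta'-\delta)\times\cP(\psi+\beta''-\delta)
\ ,\qquad H\longmapsto(A,B) \ ,
$$
such that $\phi_H=\phi_A\phi_B$ for real $H$.
\end{lemma}
\begin{proof}
We first split additively. For $0\leq\lambda\leq\delta$, the domains
$D'=D(\psi+\beta'-\lambda)$ and $D''=D(\psi+\beta''-\lambda)$ intersect in
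$D(\psi-\lambda)$. Their union is $D(\psi+\beta'+\beta''-\lambda)$, which is
Stein by (D2).

Choose an even cut-off function on $TX$ that is $0$ near $\supp\beta'$ and $1$
near $\supp\beta''$, and let $\chi$ be its composition with $\kappa_r$. Let
$H\in\cP(\psi-\lambda)$. Then $\chi H$, $(1-\chi)H$ and $H\dbar\chi$ extend
smoothly by zero to $D'$, $D''$ and $D'\cup D''$ respectively. Solve
$\dbar\sigma=H\dbar\chi$ on $D'\cup D''$ by~\eqref{eq:hor} with $\varrho=0$.
Then
$$
H=(\chi H-\sigma)+((1-\chi)H+\sigma)
$$
is a sum of holomorphic functions on $D'$ and $D''$. They depend linearly on
$H$, and are real if $H$ is. After increasing $\lambda$ by $\mu$, their norms
are at most $C(\mu r)^{-3}\|H\|$ by (D1).

Now we iterate. Put $\mu_n=2^{-n-2}\delta$ and
$\lambda_n=\mu_0+\dots+\mu_{n-1}<\delta/2$, and let $H_0=H$. Given
$H_n\in\cP(\psi-\lambda_n)$, write $H_n=A_n+B_n$ as above with $\mu=\mu_n/2$,
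and define
$$
H_{n+1}=A_n^{-1}\cdot H_n\cdot B_n^{-1}\in\cP(\psi-\lambda_{n+1}) \ .
$$
The linear terms cancel, so~\eqref{eq:prod} gives
$\|H_{n+1}\|\leq C2^{8n}r^{-8}\|H_n\|^2$. If $\|H\|\leq r^{20}$, induction
shows that all the products are defined, and that the norms of $H_n$, $A_n$ and
$B_n$ are at most $r^{7\cdot2^n}$.

The $A_n$ are all defined on $D(\psi+\beta'-\delta/2)$, and the $B_n$ on
$D(\psi+\beta''-\delta/2)$. Their flows together move points by $o(r)$. By (D1)
and Cauchy's estimates, the products $A_0\cdot A_1\cdots A_n$ and
$B_n\cdots B_1\cdot B_0$ therefore converge on the stated domains, uniformly in
$H$. The limits $A$ and $B$ are tame functions of $H$. For real $H$ we have
$$
\phi_H=\phi_{A_0}\cdots\phi_{A_n}\,\phi_{H_{n+1}}\,\phi_{B_n}\cdots\phi_{B_0} \ ,
$$
and letting $n\to\infty$ completes the proof.
\end{proof}

\section{Proof of Proposition~\ref{prop:key}}\label{s:key}

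The proof has four steps. We first use $t$ to move all singularities of a small
Hamiltonian into a set of directions $Z$. We then choose $a_r$ so that it
contracts these directions. The resulting gain of regularity allows us to
cancel the linear part of the problem, and we finish with the contraction
principle.

\subsection{Moving the singularities}\label{ss:move}
Let $S$ be the unit tangent bundle of $X$, and let $\theta^s$ be the
Hamiltonian flow of $f'$. For $y\in S$ put
$$
\ell(y)=\frac{d}{ds}\Big|_{s=0}|T\theta^s(y)|^2 \ .
$$
This expression is linear in $f'$. It is non-zero for a suitable quadratic
Hamiltonian with a critical point at the foot of $y$. As $f'$ is ample and the
list~\eqref{eq:ten} is symmetric under change of sign, the $t$-translates of
$\{\ell<0\}$ cover $S$. Hence, for some $c_0>0$, so do the translates of
$$
Z=\{\ell<-c_0\} \ .
$$
This set is open, is invariant under $y\mapsto-y$, and lies over $\supp f'$.

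Call a function $\psi\geq 0$ on $TX$ {\it attainable} if for every small
$\delta>0$ there are a constant $\Lambda_0$ and a tame map
$$
K:\cP(0)\times\cP(\Lambda_0)\longrightarrow\cP(\psi-\delta)
$$
with the following two properties. The differential of $K$ at the origin
vanishes on the second factor. For real $Y$ and $\Gamma$, the maps
$\phi_{K(Y,\Gamma)}\phi_\Gamma t$ and $\phi_Y\phi_\Gamma t$ are conjugate by an
element of $\Ha X$.

The function $0$ is attainable, and attainability passes to smaller functions.
If $\psi$ is attainable and $\psi,\beta',\beta''$ are as in
Lemma~\ref{lem:split}, then
\begin{equation}\label{eq:move}
\min\big(t_*(\psi+\beta'),\ \psi+\beta''\big)
\end{equation}
is attainable. To see this, split $K(Y,\Gamma)$ into $A$ and $B$, and replace
it by $K'=B\cdot\Gamma\cdot t_*A\cdot\Gamma^{-1}$. Each of these operations
loses an arbitrarily small $\delta$. The linear terms in $\Gamma$ cancel, and
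$$
\phi_{K'}\phi_\Gamma t=\phi_B\phi_\Gamma t\,\phi_A
=\phi_A^{-1}(\phi_K\phi_\Gamma t)\,\phi_A \ .
$$

\begin{lemma}\label{lem:attain}
For every $\Lambda>0$ there is an attainable function which is positive on
$S\setminus Z$ and at least $\Lambda$ on $TX|_Q$.
\end{lemma}
\begin{proof}
Fix a cut-off function of $|y|$ that is $0$ near $0$ and $1$ for
$|y|\geq\frac12$. Call its product with a smooth, even, non-negative function
of $y/|y|\in S$ an {\it angular} function. Put
$O_m=Z\cup t^{-1}Z\cup\dots\cup t^{-m}Z$. By descending induction we construct
attainable angular functions $\psi_m$, with fiberwise Hessian at most
$\frac12$, which are positive on $S\setminus O_m$.

As $O_{\nu-1}=S$, we can take $\psi_{\nu-1}=0$. Suppose that $\psi_m$ is given.
Its zero set in $S$ lies in $O_m=t^{-1}O_{m-1}\cup Z$. So the part of this zero
set outside $t^{-1}O_{m-1}$ and the part outside $Z$ are disjoint compact sets.
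Choose small angular functions $\beta'$ and $\beta''$ with disjoint supports,
positive on the first and on the second set respectively.
Then~\eqref{eq:move}, formed with $\psi_m$, is positive on the compact set
$S\setminus O_{m-1}$. It therefore dominates a function $\psi_{m-1}$ of the
required kind.

Finally choose a compact neighborhood $Q'$ of $Q$ disjoint from $t^{-1}Q$ and
from $\supp f'$. Take functions $\beta',\beta''\geq 0$ on $X$ with disjoint
supports, such that $\beta''=\Lambda$ on $Q$ and $\beta'=\Lambda$ outside $Q'$.
Pull them back to $TX$ and form~\eqref{eq:move} with $\psi_0$. The result is at
least $\Lambda$ over $Q$. Its second entry is positive on $S\setminus Z$. Its
first entry is positive on all of $S$, because $Z$ does not meet the fibers
over $Q'$.
\end{proof}

\subsection{The gain of regularity}\label{ss:gain}
Let $\psi$ be given by Lemma~\ref{lem:attain} with
$\Lambda>\sup\|Tb^{-1}\|^2$. Put $a^0=b\,\theta^{-s}$. We claim that, for small
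$s>0$,
\begin{equation}\label{eq:gain}
|y'|^2<1+\psi(y')\qquad\text{whenever } |y|\leq 1 \text{ and }
y'=T(a^0)^{-1}y \ .
\end{equation}
Over $Q$ this holds by the choice of $\Lambda$. Elsewhere $y'=T\theta^sy$. On
the open cone of non-zero vectors with $\ell(y/|y|)<-c_0/2$ we have $|y'|<|y|$
for all small $s>0$. The complement of this cone in $\{|y|\leq 1\}$ is compact.
There $|y|^2<1+\psi(y)$, since $\psi>0$ on $S\setminus Z$, and this inequality
persists for small $s$. This proves the claim, and we fix such an $s$.

By compactness there are $\eta,\delta>0$ such that~\eqref{eq:gain} still holds
for $|y|^2\leq 1+\eta$, with $\psi-2\delta$ in place of $\psi$. Fix the map $K$
belonging to $\psi$ and $\delta$, and fix $q$ with
$\|\partial_YK(0,0)\|\leq r^{-q}$.

Let $a^0_r$ and $f_r$ approximate $a^0$ and $f$ as in Lemma~\ref{lem:approx}.
Let $w_r$ be the Hamiltonian flow of $f_r$ at time $\varepsilon=r^p$, where
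$p\geq 1$ will be chosen below. We define
$$
a_r=w_r\,a^0_r \ .
$$
This family lies in $b\cdot\Ham X$ and satisfies (i). For every choice of $p$
it converges to $a^0$ in $C^1$, so (D3) gives
$a_r^{-1}D(\eta)\subset D(\psi-\delta)$. Therefore
\begin{equation}\label{eq:astar}
(a_r)_*:\cP(\psi-\delta)\longrightarrow\cP(\eta)
\end{equation}
is defined and has norm at most $1$. Note that $\eta$, $K$ and $q$ do not
depend on $p$.

\subsection{The linear problem}
Fix a large constant $\Lambda_1\geq\Lambda_0$, independent of $p$, such that
$D(\Lambda_1)$ contains $D(\eta)$ and $a_r^{-1}D(\eta)$.

\begin{lemma}\label{lem:lin}
For a suitable $p$ there are tame linear maps
$\mathsf G,\mathsf J,\mathsf c:\cP(\eta)\to\cP(\Lambda_1)$ such that
$\mathsf cY$ is locally constant at each time, and
$$
\big\|Y+(a_r)_*\mathsf GY-\mathsf GY+\mathsf JY-t_*\mathsf JY-\mathsf cY
\big\|_{\cP(0)}\leq r^{q+1}\|Y\| \ .
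$$
\end{lemma}
\begin{proof}
We work at each time separately, so $Y$ is a bounded holomorphic function on
$D(\eta)$. Choose a constant $\Lambda_2$ much larger than $\Lambda_1$; we shall
decrease it finitely many times by bounded amounts. Call an object
{\it moderate} if it is holomorphic on $D(\Lambda_2)$, depends linearly on $Y$,
is real for real $Y$, and is bounded by $r^{-p_0}\|Y\|$ for some $p_0$
independent of $p$. We write $\equiv$ for equality modulo moderate locally
constant functions and functions $J-t_*J$ with $J$ moderate. Every moderate
function is congruent to its average over the powers of $t$.

First we replace $Y$ by a moderate function. Put $\varrho=|\Im z|^2/r^2$. Let
$\chi$ be a cut-off function of $\varrho$, equal to $1$ for
$\varrho\leq 1+\eta/2$ and to $0$ for $\varrho\geq 1+3\eta/4$. Solve
$\dbar\sigma=Y\dbar\chi$ on $D(\Lambda_2+1)$ with the weight $n\varrho$, where
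$n=\lambda\log(1/r)$. By~\eqref{eq:hor},
$$
\int|\sigma|^2e^{-n\varrho}\leq Cr^{-2}e^{-n(1+\eta/2)}\|Y\|^2 \ .
$$
Hence $Y_1=\chi Y-\sigma$ is moderate. On $D(\eta/4)$ the function
$\sigma=Y-Y_1$ is holomorphic, and its $L^2$-norm there is at most
$Cr^{-1}e^{-n\eta/8}\|Y\|$. For a sufficiently large constant $\lambda$ we
obtain
$$
|Y-Y_1|\leq r^{q+2}\|Y\|\qquad\text{on } D(0) \ .
$$
Averaging and subtracting constants gives $Y_1\equiv Y_2$, where $Y_2$ is
moderate, is $t$-invariant, and has integral zero over each component of $X$.

Next we find a moderate $t$-invariant $1$-form $\gamma$ with
$d\gamma=Y_2\,\om$. On $X$, Hodge theory gives a primitive bounded by
$C\sup|Y_2|$. The map $\kappa_1$ identifies a fixed neighborhood of $X$ in $M$
with a neighborhood of the zero section in $TX$. The homotopy formula for the
fiberwise contraction then gives a smooth primitive $\gamma_0$ on the tube,
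with a bound of the same form. As $d\gamma_0$ has type $(2,0)$, we can solve
$\dbar\sigma_0=\gamma_0^{0,1}$ by~\eqref{eq:hor}. The form
$\gamma_0-d\sigma_0$ has type $(1,0)$ and its differential has type $(2,0)$, so
it is holomorphic. It is moderate, by the mean value property with a smooth
kernel at scale $r$ and one integration by parts. Let $\gamma$ be its average
over the powers of $t$.

Since $f$ is ample, the differentials of its translates span every cotangent
space. So the $t$-invariant endomorphism
$\mathcal E=\sum_jt^j_*(\nabla f\otimes df)$ of $TX$ is positive definite. The
vector field $\zeta=\mathcal E^{-1}\nabla f$ is supported in $\supp f$ and
satisfies $\sum_jt^j_*(\zeta\otimes df)=\id$. Let $\zeta_r$ approximate
$\zeta$, and consider the moderate function $G=\gamma(\zeta_r)$. By (F1),
$$
\sum_{j=0}^{\nu-1}t^j_*(G\,df_r)=\gamma+O(r^\infty)\|Y\| \ .
$$
Differentiating, and using $dG\wedge df_r=(X_{f_r}G)\,\om$, we find
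$$
Y_2\equiv\nu\,X_{f_r}G+O(r^\infty)\|Y\| \ .
$$

Put $\mathsf GY=\nu G/\varepsilon$. By Taylor's formula, on $D(0)$,
$$
(w_r)_*\mathsf GY-\mathsf GY
=-\nu\,X_{f_r}G+O(\varepsilon r^{-p_0-2})\|Y\| \ .
$$
We now choose $p=p_0+q+4$. Moreover, on $D(1)$ we have
$$
(a^0_r)_*\mathsf GY=\mathsf GY+O(r^\infty)\|Y\|
$$
by (F1). Over a neighborhood of $\supp f$ this holds because $a^0$ is the
identity there. Over compact subsets of the $a^0$-invariant set
$X\setminus\supp f$ it holds because $\zeta$ vanishes there, so that both sides
are $O(r^\infty)\|Y\|$. Adding up, on $D(0)$ we get
$$
Y+(a_r)_*\mathsf GY-\mathsf GY\equiv O(r^{q+2})\|Y\| \ ,
$$
which proves the lemma.
\end{proof}

\subsection{The fixed point}
Let $L=(a_r)_*\partial_YK(0,0)$. By~\eqref{eq:astar} this is a linear map
$\cP(0)\to\cP(\eta)$ of norm at most $r^{-q}$. For $Y\in\cP(0)$ and
$\Xi\in\cP(\eta)$ put
$$
\Gamma=\mathsf GLY \ ,\qquad J=\mathsf JLY \ ,\qquad K=K(Y,\Gamma) \ ,
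$$
and define
$$
\Phi(Y,\Xi)=J\cdot(a_r)_*K\cdot(a_r)_*\Gamma\cdot\Xi\cdot(t_*J)^{-1}
\cdot\Gamma^{-1}-\mathsf cLY \ .
$$
All six factors are defined on $D(\eta/2)$, so $\Phi$ is a tame map to
$\cP(0)$, say with exponent $p'$. By~\eqref{eq:prod}, its derivative with
respect to $Y$ at the origin is
$$
Y\longmapsto LY+(a_r)_*\Gamma-\Gamma+J-t_*J-\mathsf cLY \ .
$$
This has norm at most $r$ by Lemma~\ref{lem:lin}. Cauchy's estimates now give
$\|\partial_Y\Phi\|\leq\frac12$ on the ball of radius $\rho=r^{2p'+1}$.

Let $\Xi$ be the negligible Hamiltonian with $\phi_\Xi=\xi_r$ provided by
Lemma~\ref{lem:approx}(iii). For small $r$ we have $\|\Xi\|\leq\rho$ and
$\|\Phi(0,\Xi)\|\leq\rho/2$. So $\Phi(\cdot,\Xi)$ is a contraction of the closed
ball of radius $\rho$ in the real part of $\cP(0)$. Let $Y$ be its fixed point,
and put $u=\phi_K\phi_\Gamma$. Locally constant terms do not affect flows, so
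the equation $Y=\Phi(Y,\Xi)$ gives
$$
\phi_Y\phi_\Gamma t=\phi_J\,\big(a_rua_r^{-1}\xi_rt\big)\,\phi_J^{-1} \ .
$$
By the defining property of $K$, the left-hand side is conjugate to
$\phi_K\phi_\Gamma t=ut$ by an element of $\Ha X$. This yields~\eqref{eq:key},
and completes the proofs of Proposition~\ref{prop:key} and of
Theorems~\ref{th:main}, \ref{th:stab} and~\ref{th:perfect}. \qed

\section{Further results}\label{s:final}

\subsection{Group homology}
The low-degree computations of~\cite{KM} carry over to the analytic group,
taken with the discrete topology.

\begin{corollary}
For $g\geq 2$, the projection $\Sa\Sg\to\Mg$ is surjective on $H_2(-;\bZ)$ and
bijective on $H_1(-;\bZ)$. In particular, $\Sa\Sg$ is perfect for $g\geq 3$.
\end{corollary}
\begin{proof}
The projection is onto by Lemma~\ref{lem:approx}(ii). The same lemma shows that
the flux maps its kernel onto $H^1(\Sg;\bR)$. By Theorem~\ref{th:perfect}, this
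map is the abelianization of the kernel. The $\Mg$-coinvariants of
$H^1(\Sg;\bR)$ vanish~\cite[Section 2]{KM}, so the five-term exact sequence
gives the result.
\end{proof}

\subsection{Bundles that are not analytically flat}
The strongest conceivable form of Theorem~\ref{th:stab} would say that every
surface bundle over a surface is analytically flat. This is false, as a direct
consequence of a known rigidity theorem.

\begin{proposition}\label{prop:torus}
For every $g\geq 2$ there is a $\Sg$-bundle over the torus whose monodromy
lifts to $\Symp\Sg$, but not to the group of real-analytic diffeomorphisms.
\end{proposition}
\begin{proof}
Take a mapping class supported in a one-holed torus and acting hyperbolically
on its homology, and a Dehn twist along a disjoint non-separating curve. They
generate a subgroup $\bZ^2\subset\Mg$. This subgroup lifts to $\Symp\Sg$, using
representatives with disjoint supports.

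Every representative of the first class has positive topological
entropy~\cite{Manning}. The centralizer of an analytic diffeomorphism of
positive entropy, in the analytic diffeomorphism group of a closed connected
surface, is virtually cyclic; see Cantat--Cerveau~\cite{CC}, and
compare~\cite{FH}. So there is no analytic lift.
\end{proof}

This obstruction depends on commuting elements, and it disappears after
stabilization by Theorem~\ref{th:stab}. Over bases of higher genus we have
neither an obstruction nor a general construction.

\begin{problem}
Decide whether every $\Sg$-bundle over $\Sigma_h$ with $g,h\geq 2$ is
analytically flat, or at least smoothly foliated.
\end{problem}

\end{document}
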